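\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsfonts}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{example}{Example}
\numberwithin{equation}{section}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ch}{\mathfrak{C}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}
\title{The Orlicz bump theorem for product singular integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the product space analogue of the bump conjecture of Cruz-Uribe and
P\'erez, for all Journ\'e operators in two parameters, and for paraproduct free
Journ\'e operators in any number of parameters. It holds for all $1<p<\infty$,
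with no side condition on the weights, and for exactly those Young functions
allowed by the $B_p^{\ast}$ condition of Liu and Luque.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{Le}, Lerner settled the bump conjecture of Cruz-Uribe and P\'erez (see
\cite{CMP}), the case $p=2$ being obtained at the same time by Nazarov, Reznikov,
Treil and Volberg \cite{NRTV}. The conjecture concerns the inequality
\begin{equation}
\Vert w\,T(fu)\Vert_{L^p}\leq C\Vert f\Vert_{L^p},\qquad fu\in L^2, \label{norm}
\end{equation}
where $u,w\geq0$ are measurable on $\mathbb{R}^N$. For $u=1/v$ it says that $T$
maps $L^p(v^p)$ to $L^p(w^p)$. A \emph{Young function} is a convex increasing
bijection $A$ of $[0,\infty)$ with $A(t)/t\to\infty$ as $t\to\infty$. We write
$\bar A$ for its complementary function, $\av{f}{R}$ for the mean of $f$ over
$R$, and
\[
\Vert f\Vert_{A,R}\equiv\inf\{\lambda>0:\av{A(|f|/\lambda)}{R}\leq1\}.
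\]

\begin{theorem}[Lerner \cite{Le}; Nazarov, Reznikov, Treil and Volberg \cite{NRTV} for $p=2$]
\label{one par}Suppose that $1<p<\infty$, and that the Young functions $A,B$
satisfy $\int_1^\infty\bar A(t)t^{-p'-1}dt<\infty$ and
$\int_1^\infty\bar B(t)t^{-p-1}dt<\infty$. If
$\Vert w\Vert_{A,Q}\Vert u\Vert_{B,Q}$ is bounded over all cubes $Q$, then
(\ref{norm}) holds for every Calder\'on--Zygmund operator $T$.
\end{theorem}

There have since been several refinements in one parameter, among them the
entropy bumps of Treil and Volberg \cite{TrVo} and the separated bump theorem in
$L^2$ of Zhou \cite{Zh}.

Now write $\mathbb{R}^N=\mathbb{R}^{n_1}\times\dots\times\mathbb{R}^{n_d}$ with
$d\geq2$, and call a product of $d$ cubes a \emph{rectangle}. The natural
operators here are those of Journ\'e \cite{Jo}, such as the multiple Hilbert
transform, and their one weight theory goes back to R. Fefferman and Stein
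\cite{FeSt}, \cite{Fe}. The natural Young functions were identified by Liu and
Luque \cite{LiLu}. With
\[
L(t)\equiv\log^{d-1}(e+t),
\]
they showed that the strong Orlicz maximal operator associated with $\bar B$ is
bounded on $L^p$ precisely when
\begin{equation}
\int_1^\infty\frac{\bar B(t)\,L(\bar B(t))}{t^p}\,\frac{dt}{t}<\infty,\label{Bp}
\end{equation}
a condition written $\bar B\in B_p^\ast$. They deduced a bump theorem for the
strong maximal function, under a side condition of $A_\infty$ type on one of the
weights. For singular integrals the one parameter methods meet real obstacles.
Lerner's proof rests on sparse domination, whose direct analogue fails even for
the strong maximal function \cite{BCOR}, and Neugebauer's treatment of power
bumps \cite{Ne} relies on two weight maximal inequalities. We have not found in
the literature any extension of Theorem \ref{one par} to rectangles that is free
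of side conditions.

In this paper we show that Theorem \ref{one par} does extend, with the best
possible Young functions. Namely, if $1<p<\infty$, $\bar A\in B_{p'}^\ast$ and
$\bar B\in B_p^\ast$, then the single condition
\begin{equation}
\mathbb{A}(u,w)\equiv\sup_{\text{rectangles }R}\Vert w\Vert_{A,R}\Vert u\Vert_{B,R}<\infty
\label{bump}
\end{equation}
(in which both factors are understood to be finite) implies (\ref{norm}) for
\emph{every} Journ\'e operator when $d=2$, and for every paraproduct free
Journ\'e operator when $d\geq3$. Moreover, for the multiple Hilbert transform the
implication is false for every other pair of Young functions. See Theorem
\ref{main} below.

Our starting point is the method by which Sawyer and Wang \cite{SaWa}, building
on Tanaka and Yabuta \cite{TaYa}, proved a $\theta$-bump theorem for product
fractional integrals when $p<q$.\footnote{The bump condition and H\"older's
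inequality split a sum over rectangles into two embeddings with one weight each.
Such an embedding can then be proved one variable at a time, because the one
parameter estimate holds for every weight, and so for the weights that the
iteration itself produces.} We replace their Carleson embedding, which needs
$p<q$, by an embedding for Haar coefficients that costs one logarithm per
variable. Embeddings of this kind were introduced in one parameter in
\cite{NRTV}. This settles the case $p=2$. For $p>2$ we run a second iteration,
which moves the cancellation from the function on one side to the weight on the
other. Its model is Merryfield's lemma \cite{Me}; see also Brossard \cite{Br}.

\subsection{Preliminaries}

All functions below are locally integrable. Implied constants may depend on the
dimensions, the exponents and the Young functions, but never on weights, grids,
or the integer $k$. Note that $L(tt')\lesssim L(t)L(t')$.

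Let $\mathcal{D}$ be a dyadic grid in $\mathbb{R}^n$. For $K\in\mathcal{D}$ let
$\ch^i(K)$ consist of its descendants $i$ generations down, let
$e_K\equiv\mathbf{1}_K/|K|$, and let $h_K$ be an $L^2$ normalized cancellative
Haar function on $K$, whose signature we fix and suppress. For a function $\Phi$
on $\mathcal{D}$ let $P\Phi(K)$ be its mean over $\ch^1(K)$, so that $P^i\Phi(K)$
is its mean over $\ch^i(K)$. A sequence $\alpha_K\geq0$ is \emph{Carleson} if
$\sum_{K\subset\Omega}\alpha_K\leq|\Omega|$ for every union $\Omega$ of dyadic
cubes. Integration over level sets then gives
\begin{equation}
\sum_K\alpha_K\xi_K\leq\int\sup_K\xi_K\mathbf{1}_K,\qquad\xi_K\geq0.\label{car}
\end{equation}
We use the same definition for dyadic rectangles, and (\ref{car}) persists.

A \emph{finite tree} $\T$ consists of the dyadic subcubes of finitely many dyadic
cubes of equal size, down to some fixed generation. Its smallest cubes are its
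\emph{leaves}. Fix $1<s\leq2$. Let $\Var_K(\rho)$ be the mean of
$|\av{\rho}{K'}-\av{\rho}{K}|^2$ over $K'\in\ch^1(K)$, and for $\rho\geq0$ and
$K\in\T$ define
\[
c_K(\rho)\equiv
\begin{cases}
\left(\Var_K(\rho)\,\av{\rho}{K}^{s-2}\right)^{1/s}&\text{if $K$ is not a leaf,}\\
\av{\rho}{K}&\text{if $K$ is a leaf,}
\end{cases}
\]
with $c_K(\rho)=0$ if $\av{\rho}{K}=0$. Clearly $c_K(\rho)\lesssim\av{\rho}{K}$.
We will use repeatedly that
\begin{equation}
(x,y)\mapsto|x|^ry^{1-r}\ \text{ is convex for }y>0,\ \text{ whenever }r\geq1.\label{persp}
\end{equation}
With $r=2/s$ this shows that $c_K(\rho)$ is a convex function of the means of
$\rho$ over the children of $K$. So if $\rho$ depends on a further variable $z$,
Jensen's inequality gives
\begin{equation}
c_K\Big(\frac1{|E|}\int_E\rho(\cdot,z)dz\Big)\leq\frac1{|E|}\int_Ec_K(\rho(\cdot,z))dz.
\label{jensen}
\end{equation}

Here are the two inequalities that we will iterate. For $y\geq1$ put
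\[
\psi_{-1}(y)\equiv\mathbf{1}_{[1,2]}(y),\qquad
\psi_j(y)\equiv y^{1-s}\log^j(e+y),\quad j=0,1,2,\dots
\]

\begin{lemma}
\label{embed}Suppose that $\mu\geq1$, $\rho\geq0$ and $j\geq-1$. Then
\begin{equation}
\sum_{K\in\T}|K|\,c_K(\rho)^s\,\psi_j(\av{\mu}{K})\lesssim\int\rho^s\,\psi_{j+1}(\mu).\label{e1}
\end{equation}
If $s=2$, we also have, for complex valued $F$ and Carleson $\alpha$,
\begin{align}
\sum_{K\in\mathcal{D}}|\ip{F}{h_K}|^2\,\psi_j(\av{\mu}{K})&\lesssim\int|F|^2\psi_{j+1}(\mu),\label{e2}\\
\sum_{K\in\mathcal{D}}\alpha_K|\av{F}{K}|^2\,\psi_{-1}(\av{\mu}{K})&\lesssim\int|F|^2\psi_0(\mu).\label{e3}
\end{align}
\end{lemma}

\begin{proof}
Let $\chi(y)=y+\sqrt y$ and $U(x,y)=x^s\chi(y)^{1-s}$ for $x\geq0$, $y\geq1$. With
$r=x/\chi(y)>0$, the second derivative of $U$ in the direction $(\dot x,\dot y)$ is
\[
s(s-1)\,r^{s-2}\chi^{-1}(\dot x-r\chi'\dot y)^2+(s-1)\,r^s|\chi''|\,\dot y^2.
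\]
Thus $U$ is convex, and for $y\leq2^{n+1}$ this derivative is at least a multiple of
\[
x^{s-2}\left\{(\dot x-r\chi'\dot y)^2+r^2\dot y^2\right\}\gtrsim x^{s-2}\dot x^2.
\]
Put $U(K)=U(\av{\rho}{K},\av{\mu}{K})$, so that $PU\geq U$. Suppose that $K$ is not a
leaf and that $\av{\mu}{K}\leq2$. On the segment joining the point belonging to $K$ to
the point belonging to a child, we have $y\leq2^{n+1}$ and $x\leq2^n\av{\rho}{K}$.
Since $s\leq2$, Taylor's formula gives $(PU-U)(K)\gtrsim c_K(\rho)^s$. For a leaf
with $\av{\mu}{K}\leq2$ we have $U(K)\gtrsim c_K(\rho)^s$. Telescoping, and then
using convexity, we obtain
\[
\sum_{K\in\T:\ \av{\mu}{K}\leq2}|K|c_K(\rho)^s\lesssim\sum_{\text{leaves }K}|K|U(K)
\leq\int\rho^s\mu^{1-s},
\]
which is (\ref{e1}) for $j=-1$. For $j\geq0$ apply this with $1+2^{-m}\mu$ in place
of $\mu$, multiply by $2^{m(1-s)}(1+m)^j$, and sum over $m\geq0$. This gives
(\ref{e1}), because
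\[
\psi_j(y)\lesssim\sum_{m:\ 2^m\geq y}2^{m(1-s)}(1+m)^j\quad\text{and}\quad
\sum_{m\geq0}(1+m)^j(2^m+y)^{1-s}\lesssim\psi_{j+1}(y).
\]
For (\ref{e2}) split $F$ into four nonnegative parts, use
$|\ip{\rho}{h_K}|^2\leq|K|\Var_K(\rho)$, and let $\T$ exhaust $\mathcal{D}$. Finally,
since $\mu\geq1$, the sequence $\alpha$ is also Carleson for the measure $\mu\,dx$.
If $\av{\mu}{K}\leq2$, then $|\av{F}{K}|$ is at most twice the mean of $|F|/\mu$ over
$K$ with respect to that measure. So (\ref{e3}) follows from the dyadic Carleson
embedding theorem in $L^2(\mu\,dx)$.
\end{proof}

\begin{lemma}
\label{transfer}Suppose that $0<b<1$, $0\leq i<k$, $\mu\geq1$, $\rho\geq0$, and that
$\alpha$ is Carleson. Put $\Phi(I)\equiv|\av{F}{I}|^2\av{\mu}{I}^{-b}$. Then
\[
\sum_{K\in\T}\av{\rho}{K}^s\Big\{\sum_{I\in\ch^i(K)}\frac{|\ip{F}{h_I}|^2}{\av{\mu}{I}^{b}}
+\alpha_K\Phi(K)\Big\}\lesssim k^2\sum_{K\in\T}c_K(\rho)^s\sum_{I\in\ch^k(K)}|I|\,\Phi(I).
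\]
\end{lemma}

\begin{proof}
We first claim that if $a>1$, and $V\geq0$ is any function on $\mathcal{D}$ with
$PV\geq V$, then $Z=V^a$ satisfies
\begin{equation}
\sum_{K\in\T}|K|\av{\rho}{K}^s\,(P^kZ-Z)(K)\lesssim k^2\sum_{K\in\T}|K|c_K(\rho)^s\,P^kZ(K).
\label{cacc}
\end{equation}
Note that $P^lZ$ increases with $l$. Put $\Gamma=P^kZ-Z$ and
$\Psi=\sum_{l=0}^{k-1}P^lZ$, so that $P\Psi-\Psi=\Gamma$. By homogeneity and
compactness,
\[
(y^{a/2}-x^{a/2})^2\lesssim y^a-x^a-ax^{a-1}(y-x),\qquad x,y\geq0.
\]
Take $x=V(K)$ and $y=V(I)$, and average over $I\in\ch^l(K)$, where $1\leq l\leq k$.
Since $P^lV\geq V$, the mean of $(Z(I)^{1/2}-Z(K)^{1/2})^2$ is at most
$C\Gamma(K)$. By the Cauchy--Schwarz inequality, the mean of $|Z(I)-Z(K)|$ is then at
most $C(\Gamma(K)P^kZ(K))^{1/2}$. Summing in $l$ we get
\begin{equation}
|\Psi(K')-kZ(K)|\lesssim k\left(\Gamma(K)\,P^kZ(K)\right)^{1/2},\qquad K'\in\ch^1(K).\label{osc}
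\end{equation}
Now let $W(K)=\av{\rho}{K}^s$, suppose that $K$ is not a leaf, and let $\mathbf{E}$
denote the mean over $K'\in\ch^1(K)$. Using $\Psi\geq0$, the convexity of $t^s$, the
identity $\mathbf{E}\av{\rho}{K'}=\av{\rho}{K}$, and then (\ref{osc}), we have at $K$
\begin{align*}
P(\Psi W)-\Psi W&=W\Gamma+\mathbf{E}\left[\Psi(K')(W(K')-W(K))\right]\\
&\geq W\Gamma+s\av{\rho}{K}^{s-1}\,
\mathbf{E}\left[(\Psi(K')-kZ(K))(\av{\rho}{K'}-\av{\rho}{K})\right]\\
&\geq W\Gamma-Ck\,(W\Gamma)^{1/2}\left(c_K(\rho)^sP^kZ\right)^{1/2}\\
&\geq\tfrac12W\Gamma-Ck^2c_K(\rho)^sP^kZ.
\end{align*}
Multiply by $|K|$ and sum. The left side telescopes to at most the sum of
$|K|\Psi W$ over the leaves, and at a leaf both $\Psi W$ and $W\Gamma$ are at most
$k\,c_K(\rho)^sP^kZ$. This proves (\ref{cacc}).

Now take $a=2-b$ and $V=\Phi^{1/a}$, so that $PV\geq V$ by (\ref{persp}). Completing
the square shows that the second derivative of $|x|^2y^{-b}$ in the direction
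$(\dot x,\dot y)$ is at least $2\frac{1-b}{1+b}y^{-b}|\dot x|^2$. Taylor's formula
therefore gives $|I|(P\Phi-\Phi)(I)\gtrsim|\ip{F}{h_I}|^2\av{\mu}{I}^{-b}$. Since
$P^k\Phi-\Phi\geq P^i(P\Phi-\Phi)$, the first term in braces is controlled by
(\ref{cacc}).

For the second term we use a device from the Bellman function proof of the Carleson
embedding theorem \cite{NaTr}. Let $M(K)=|K|^{-1}\sum_{I\subset K}\alpha_I\in[0,1]$,
so that $PM(K)=M(K)-\alpha_K/|K|$. Fix $1<\tilde a<a$, and put
\[
\widetilde V=V^{a/\tilde a}(1+M)^{1-a/\tilde a},\qquad Z=\widetilde V^{\tilde a}\leq\Phi.
\]
By (\ref{persp}), $P\widetilde V\geq V^{a/\tilde a}(1+PM)^{1-a/\tilde a}\geq\widetilde V$, and so
\[
PZ-Z\geq\Phi\left\{(1+PM)^{\tilde a-a}-(1+M)^{\tilde a-a}\right\}\gtrsim\Phi\,\frac{\alpha_K}{|K|}.
\]
It remains to apply (\ref{cacc}) with $1$ in place of $k$, and to note that
$PZ\leq P^k\Phi$.
\end{proof}

\section{The $d$-parameter theory}

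We first prove the bump theorem for dyadic model forms, and then pass to singular
integrals.

\subsection{The bump condition for model forms}

Let $\mathcal{R}=\mathcal{D}_1\times\dots\times\mathcal{D}_d$ be a product of dyadic
grids. For $K=K_1\times\dots\times K_d\in\mathcal{R}$ and a multi-index $i$, define
$h_K$ and $\ch^i(K)$ by taking products. A \emph{model form of complexity} $k\geq1$
is a sum $\Lambda=\sum_{K\in\mathcal{R}}\Lambda_K$ of one of the following kinds,
where $i,j$ are fixed and all of their entries are less than $k$.

(\textbf{a}) A \emph{shift}:
\[
\Lambda_K(F,G)=\sum_{I\in\ch^i(K)}\sum_{J\in\ch^j(K)}\frac{\sqrt{|I||J|}}{|K|}\,
|\ip{F}{h_I}|\,|\ip{G}{h_J}|.
\]

(\textbf{b}) When $d=2$, a \emph{partial paraproduct}: with $\alpha^{I,J}$ Carleson on
$\mathcal{D}_1$ for each $I,J$,
\[
\Lambda_K(F,G)=\sum_{I\in\ch^i(K_2)}\sum_{J\in\ch^j(K_2)}
\frac{\sqrt{|I||J|\,\alpha^{I,J}_{K_1}}}{|K_2|}\,
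|\ip{F}{e_{K_1}\otimes h_I}|\,|\ip{G}{h_{K_1}\otimes h_J}|.
\]

(\textbf{c}) When $d=2$, a \emph{full paraproduct}: with $\alpha$ Carleson on
$\mathcal{R}$, the term $\Lambda_K(F,G)$ is
\[
\sqrt{\alpha_K}\,|\av{F}{K}|\,|\ip{G}{h_K}|\qquad\text{or}\qquad
\sqrt{\alpha_K}\,|\ip{F}{e_{K_1}\otimes h_{K_2}}|\,|\ip{G}{h_{K_1}\otimes e_{K_2}}|.
\]
We also allow the forms obtained by interchanging $F$ and $G$, or the two
variables. For $\X\subset\mathcal{R}$ we write $\Lambda_\X\equiv\sum_{K\in\X}\Lambda_K$.

\begin{theorem}
\label{model}Suppose that $1<p<\infty$, $\bar A\in B^\ast_{p'}$, $\bar B\in B_p^\ast$
and $\delta>0$. Then every model form of complexity $k$ satisfies
\[
\Lambda(fu,gw)\leq C_\delta\,2^{\delta k}\,\mathbb{A}(u,w)\,\Vert f\Vert_{L^p}\Vert g\Vert_{L^{p'}}.
\]
\end{theorem}

\begin{proof}
By symmetry we may assume that $p\geq2$, and by homogeneity that
$\mathbb{A}(u,w)=\frac12$. Put
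\[
\gamma\equiv p'-1=p'/p,
\]
and let $\eta$ be as in Proposition \ref{single} below. For a small $\zeta>0$, let
$B_\ast$ be the regularization of $B$ given by Lemma \ref{regular} in the appendix.
Let $A_\ast$ be that of $A$, with $p$ and $p'$ interchanged. For
$\lambda\in2^{\mathbb{Z}}$ define
\[
\sigma_\lambda\equiv B_\ast(u/\lambda),\qquad\omega_\lambda\equiv A_\ast(\lambda w),\qquad
\X_\lambda\equiv\{K\in\mathcal{R}:\lambda/2<\Vert u\Vert_{B,K}\leq\lambda\}.
\]
By Lemma \ref{regular}(1), the means of $\sigma_\lambda$ and $\omega_\lambda$ over
any $K\in\X_\lambda$ are at most $1$. For an arbitrary rectangle $R$ with
$r\equiv\Vert u\Vert_{B,R}/\lambda>0$, we have $\Vert\lambda w\Vert_{A,R}\leq1/r$.
Parts (1) and (2) of that lemma then give
\[
\av{\sigma_\lambda}{R}\leq\max\{r^{p'-\zeta},r^{p'+\zeta}\},\qquad
\av{\omega_\lambda}{R}\leq\max\{r^{-p-\zeta},r^{-p+\zeta}\}.
\]
Choose $\zeta$ so small that $p'+\zeta\leq(p-\zeta)(\gamma+\eta)$ and
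$p'-\zeta\geq(p+\zeta)(\gamma-\eta)$. Considering $r\geq1$ and $r\leq1$ in turn, we
see that $(\sigma,\omega)=(\sigma_\lambda,\omega_\lambda)$ satisfies
\begin{equation}
\av{\sigma}{R}\,\min\left\{\av{\omega}{R}^{\gamma-\eta},\av{\omega}{R}^{\gamma+\eta}\right\}\leq1
\qquad\text{for all }R\in\mathcal{R}.\label{H}
\end{equation}
Rectangles with $\Vert u\Vert_{B,R}=0$ satisfy (\ref{H}) trivially, and contribute
nothing to $\Lambda(fu,gw)$.

Write $fu/\lambda=f_\lambda\sigma_\lambda$ and $\lambda gw=g_\lambda\omega_\lambda$.
Lemma \ref{regular}(3) says that, pointwise,
\[
\sum_\lambda|f_\lambda|^p\sigma_\lambda L(\sigma_\lambda)\lesssim|f|^p,\qquad
\sum_\lambda|g_\lambda|^{p'}\omega_\lambda L(\omega_\lambda)\lesssim|g|^{p'}.
\]
Since $\Lambda(fu,gw)=\sum_\lambda\Lambda_{\X_\lambda}(f_\lambda\sigma_\lambda,g_\lambda\omega_\lambda)$,
the proof is completed by the next proposition and H\"older's inequality in $\lambda$.
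\end{proof}

\begin{proposition}
\label{single}Given $p\geq2$ and $\delta>0$, there is $0<\eta<\gamma$ with this
property. If $\sigma,\omega\geq0$ satisfy (\ref{H}), and if $\av{\sigma}{K}\leq1$ and
$\av{\omega}{K}\leq1$ for all $K\in\X$, then
\[
\Lambda_\X(f\sigma,g\omega)\leq C_\delta\,2^{\delta k}\,
\Vert f\Vert_{L^p(\sigma L(\sigma))}\Vert g\Vert_{L^{p'}(\omega L(\omega))}.
\]
\end{proposition}

We prove this for $p=2$ in the next subsection, and for $p>2$ in the one after.
By monotone convergence we take $\X$ to be finite.

\subsection{Separation of the weights}

Call $\mu$ \emph{adapted} to $\X$ if $\mu\geq1$ and $\av{\mu}{K}\leq2$ for all
$K\in\X$. By a \emph{square sum} $\Q_\X(F,\mu)$ we mean any of the expressions
\begin{gather}
\sum_{K\in\X}\sum_{I\in\ch^i(K)}\frac{|\ip{F}{h_I}|^2}{\av{\mu}{I}},\tag{I}\\
\sum_{K\in\X}\sum_{I\in\ch^i(K_2)}\alpha^I_{K_1}
\frac{|\ip{F}{e_{K_1}\otimes h_I}|^2}{\av{\mu}{K_1\times I}},\tag{II}\\
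\sum_{K\in\X}\alpha_K|\av{F}{K}|^2.\tag{III}
\end{gather}
Here the entries of $i$ are less than $k$, each $\alpha^I$ is Carleson on
$\mathcal{D}_1$, and $\alpha$ is Carleson on $\mathcal{R}$. Types (II) and (III)
occur only for $d=2$, and the variables in (II) may be interchanged. All of our
bounds for square sums will be uniform in the Carleson sequences.

\begin{lemma}
\label{separate}Let $\mu$ and $\nu$ be adapted to $\X$. For each model form and each
pair $F,G$ there are square sums $\Q,\Q'$ such that
\[
\Lambda_\X(F,G)^2\lesssim k\,\Q_\X(F,\mu)\,\Q'_\X(G,\nu).
\]
\end{lemma}

\begin{proof}
In case (\textbf{a}) we have $\sum_{I\in\ch^i(K)}|I|\av{\mu}{I}\leq2|K|$, and
likewise for $\nu$. So the Cauchy--Schwarz inequality yields two sums of type (I).

In case (\textbf{b}) the same inequality bounds $\Lambda_\X(F,G)^2$ by
\[
\Big(\sum_{K,I,J}\frac{|J|\av{\nu}{K_1\times J}\,\alpha_{K_1}^{I,J}}{|K_2|}
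\frac{|\ip{F}{e_{K_1}\otimes h_I}|^2}{\av{\mu}{K_1\times I}}\Big)
\Big(\sum_{K,I,J}\frac{|I|\av{\mu}{K_1\times I}}{|K_2|}
\frac{|\ip{G}{h_{K_1}\otimes h_J}|^2}{\av{\nu}{K_1\times J}}\Big).
\]
After summing in $I$, the second factor is at most twice a sum of type (I). For the
first factor fix $I$, and hence $K_2$, and put
\[
\tilde\alpha_{K_1}\equiv\mathbf{1}_\X(K_1\times K_2)\sum_{J\in\ch^j(K_2)}
\frac{|J|}{|K_2|}\av{\nu}{K_1\times J}\,\alpha^{I,J}_{K_1}.
\]
We must show that $\sum_{K_1\subset K_0}\tilde\alpha_{K_1}\lesssim k|K_0|$ for
$K_0\in\mathcal{D}_1$. By passing to maximal cubes we may assume that
$K_0\times K_2\in\X$. The means $\av{\nu}{K_1\times J}$ that occur are at most
$2^{Nk+1}$. Hence (\ref{car}) and the weak type $(1,1)$ bound for the dyadic maximal
function give, for each $J$,
\begin{align*}
\sum_{\substack{K_1\subset K_0\\K_1\times K_2\in\X}}\av{\nu}{K_1\times J}\,\alpha^{I,J}_{K_1}
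&\leq\int_{K_0}\min\Big\{2^{Nk+1},\sup_{x_1\in K_1\subset K_0}\av{\nu}{K_1\times J}\Big\}dx_1\\
&\leq|K_0|\left(1+(Nk+1)\av{\nu}{K_0\times J}\right).
\end{align*}
Averaging in $J$ gives the required bound. Thus the first factor is at most $Ck$
times a sum of type (II).

In case (\textbf{c}) the first form splits at once into types (III) and (I). For the
second, denote the absolute values of the two coefficients by $F_K$ and $G_K$, and
set them to zero off $\X$. Dyadic product $H^1$--$BMO$ duality (see \cite{ChFe},
\cite{HPW}) states that
$\sum\sqrt{\alpha_K}\xi_K\lesssim\int(\sum\xi_K^2\mathbf{1}_K/|K|)^{1/2}$ for
$\xi_K\geq0$. Therefore
\begin{align*}
\Lambda_\X(F,G)&\lesssim\int\Big(\sum_{K_2}\sup_{K_1}\frac{F_K^2\mathbf{1}_K}{|K_2|}\Big)^{\frac12}
\Big(\sum_{K_1}\sup_{K_2}\frac{G_K^2\mathbf{1}_K}{|K_1|}\Big)^{\frac12}\\
&\leq\Big(\sum_{K_2}\int\sup_{K_1}F_K^2\mathbf{1}_{K_1}dx_1\Big)^{\frac12}
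\Big(\sum_{K_1}\int\sup_{K_2}G_K^2\mathbf{1}_{K_2}dx_2\Big)^{\frac12}.
\end{align*}
For fixed $K_2$, the first integral equals $\sum_{K_1}|E_{K_1}|F_K^2$ for some
pairwise disjoint sets $E_{K_1}\subset K_1$, and the sequence $|E_{K_1}|$ is
Carleson. The second integral is similar, so both sums are at most twice a sum of
type (II) with $i=0$.
\end{proof}

\begin{proposition}
\label{iterate}If $\mu$ is adapted to $\X$, then every square sum satisfies
\[
\Q_\X(F,\mu)\lesssim k\int|F|^2\,\frac{L(\mu)}{\mu}.
\]
\end{proposition}

\begin{proof}
We iterate as in \cite{SaWa} and \cite{TaYa}. Take $s=2$, and let $\tilde\mu\geq1$
be arbitrary. Write $I=I_1\times I'$ and $x=(x_1,x')$. For fixed $I'$, apply
(\ref{e2}) with $j=-1$ to the function $x_1\mapsto\ip{F(x_1,\cdot)}{h_{I'}}$ and the
weight $x_1\mapsto\av{\tilde\mu(x_1,\cdot)}{I'}$. Then, for fixed $x_1$, apply it in
the second variable with $j=0$, and so on. We obtain
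\begin{align*}
\sum_{I\in\mathcal{R}}|\ip{F}{h_I}|^2\psi_{-1}(\av{\tilde\mu}{I})
&\lesssim\int\sum_{I'}|\ip{F(x_1,\cdot)}{h_{I'}}|^2\,\psi_0(\av{\tilde\mu(x_1,\cdot)}{I'})\,dx_1\\
&\lesssim\dots\lesssim\int|F|^2\psi_{d-1}(\tilde\mu).
\end{align*}
Each rectangle $I$ in a sum of type (I) occurs only once, and satisfies
$2^{m-1}<\av{\mu}{I}\leq2^m$ for some $0\leq m\leq Nk+1$. Taking
$\tilde\mu=1+2^{-m}\mu$, we see that the terms with a given $m$ contribute at most
\[
C2^{-m}\int|F|^2\psi_{d-1}(1+2^{-m}\mu)\lesssim\int|F|^2\frac{L(\mu)}{\mu}.
\]Type (II) is the same, with (\ref{e3}) in place of (\ref{e2}) at the first step.

For type (III) we use the inequality of Jessen, Marcinkiewicz and Zygmund \cite{JMZ}
for the strong maximal function $\mathcal{M}$,
\begin{equation}
|\{\mathcal{M}F>\lambda\}|\lesssim\int\frac{|F|}{\lambda}L\Big(\frac{|F|}\lambda\Big).\label{jmz}
\end{equation}
Let $\phi=|F|/\mu$ and $F^\ast=\sup_{K\in\X}\av{|F|}{K}\mathbf{1}_K$. Since $\mu$ is
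adapted, $F^\ast\leq2\lambda+\mathcal{M}(F\mathbf{1}_{\{\phi>\lambda\}})$ for every
$\lambda>0$. So (\ref{car}) and (\ref{jmz}) give
\[
\Q_\X(F,\mu)\lesssim\int_0^\infty\lambda\,|\{F^\ast>3\lambda\}|\,d\lambda
\lesssim\int|F|L(\mu)\int_0^\phi L\Big(\frac\phi\lambda\Big)d\lambda\,dx
\lesssim\int|F|L(\mu)\phi.\qedhere
\]
\end{proof}

Taking $\mu=1+\sigma$ and $\nu=1+\omega$ in the last two results, we find that
\begin{equation}
\Lambda_\X(f\sigma,g\omega)\lesssim k^{3/2}\,\Vert f\Vert_{L^2(\sigma L(\sigma))}
\Vert g\Vert_{L^2(\omega L(\omega))},\label{two}
\end{equation}
and this is the case $p=2$ of Proposition \ref{single}.

\subsection{Exponents larger than $2$}

So far the bump condition has been used only on the rectangles in $\X$. We now use
(\ref{H}), which involves all rectangles, to bound a square sum of $F$ in terms of
the \emph{other} weight.

Let $p>2$, so that $\gamma<1$ and $(1+\gamma)(1-\frac2p)=\frac{p-2}{p-1}<1$. We can
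therefore fix $0<\varepsilon\leq\frac13$ and $q>p$ such that
\begin{equation}
3\varepsilon N<\delta,\qquad s\equiv1+(1+2\varepsilon)\gamma\leq2,\qquad
s\Big(1-\frac2q\Big)<1,\label{par1}
\end{equation}
and then $\eta>0$ such that
\begin{equation}
(1+\varepsilon)(\gamma+\eta)<s-1<(1+3\varepsilon)(\gamma-\eta).\label{par2}
\end{equation}

\begin{proposition}
\label{other}Suppose that (\ref{H}) holds, that $|F|\leq\sigma$, and that
$0<t\leq1$. If $\av{\sigma}{K}\leq1$ and $\av{\omega}{K}>t/2$ for all $K\in\X$, then
every square sum satisfies
\[
\Q_\X(F,1+\sigma)\lesssim k^{2d}\,2^{3\varepsilon Nk}\,t^{-s}\int\omega L(\omega).
\]
\end{proposition}

\begin{proof}
A sum of type (III) is at most $|\{\mathcal{M}\omega>t/2\}|$. In that case the
conclusion follows from (\ref{jmz}), since $t^{-1}L(1/t)\lesssim t^{-s}$.

For the other two types let $\mu=1+\sigma$ and $b=1-\varepsilon$, and choose finite
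trees with $\X\subset\T\equiv\T_1\times\dots\times\T_d$. For $K\in\T$ put
$\omega_K^{0}=\omega$ and $\omega_K^{m}=c_{K_m}(\omega_K^{m-1})$, where $c_{K_m}$ acts
in the variable $x_m$. Thus $\omega^m_K$ is a function of $x_{m+1},\dots,x_d$ that
depends only on $K_1,\dots,K_m$, and $\omega_K^d$ is a number with
$\omega^d_K\lesssim\av{\omega}{K}$. For $0\leq m\leq d$ define
\[
S_m\equiv\sum_{K\in\T}\av{\omega_K^m}{K_{m+1}\times\dots\times K_d}^s\sum_I|I_1|\cdots|I_m|\,
\frac{|\ip{F}{e_{I_1}\otimes\dots\otimes e_{I_m}\otimes h_{I_{m+1}}\otimes\dots\otimes h_{I_d}}|^2}
{\av{\mu}{I}^{b}},
\]
where $I_l\in\ch^k(K_l)$ for $l\leq m$, and $I_l\in\ch^{i_l}(K_l)$ for $l>m$.

We claim that $S_{m-1}\lesssim k^2S_m$. Indeed, fix $K_l$ and $I_l$ for all
$l\neq m$. Apply Lemma \ref{transfer} in the variable $x_m$ to the following three
functions: the pairing of $F$ in the other variables that appears in $S_{m-1}$, the
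mean of $\mu$ over $\prod_{l\neq m}I_l$, and
\[
\rho(x_m)=\av{\omega_K^{m-1}(x_m,\cdot)}{K_{m+1}\times\dots\times K_d}.
\]
The claim follows, because
$c_{K_m}(\rho)\leq\av{\omega_K^m}{K_{m+1}\times\dots\times K_d}$ by (\ref{jensen}).

Since $\mu\geq1$, a sum of type (I) is at most $(2/t)^sS_0$. For a sum of type (II),
the same argument with the Carleson term of Lemma \ref{transfer} gives the bound
$Ck^2t^{-s}S_1$. In both cases,
\begin{equation}
\Q_\X(F,\mu)\lesssim k^{2d}t^{-s}S_d,\qquad
S_d=\sum_{K\in\T}(\omega_K^d)^s\sum_{I\in\ch^{(k,\dots,k)}(K)}|I|\,\frac{|\av{F}{I}|^2}{\av{\mu}{I}^b}.
\label{Sd}
\end{equation}

No cancellation of $F$ remains in $S_d$. We have
$y^2(1+y)^{-b}\leq\min\{y^{1+\varepsilon},y^{1+3\varepsilon}\}$ for $y\geq0$, and
$|\av{F}{I}|\leq\av{\sigma}{I}\leq2^{Nk}\av{\sigma}{K}$. Hence the inner sum in $S_d$
is at most
\[
2^{3\varepsilon Nk}\,|K|\,\min\left\{\av{\sigma}{K}^{1+\varepsilon},\av{\sigma}{K}^{1+3\varepsilon}\right\}.
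\]
Suppose that $\tau/2<\av{\omega}{K}\leq\tau$ with $\tau\in2^{\mathbb{Z}}$. By
(\ref{H}), this minimum is at most $C\tau^{-(1+\varepsilon)(\gamma+\eta)}$ if
$\tau\leq1$, and at most $C\tau^{-(1+3\varepsilon)(\gamma-\eta)}$ if $\tau>1$. So by
(\ref{par2}) there is $\eta'>0$ such that
\[
S_d\lesssim2^{3\varepsilon Nk}\sum_{\tau\in2^{\mathbb{Z}}}\tau^{1-s}\min\{\tau,1/\tau\}^{\eta'}
\sum_{K\in\T:\ \av{\omega}{K}\leq\tau}|K|(\omega_K^d)^s.
\]

The last sum involves one weight only, and we iterate again. Let $\nu=1+\omega/\tau$.
Apply (\ref{e1}) in the variable $x_m$ for $m=d,d-1,\dots,1$, with $j=d-m-1$, with
$\rho=\omega_K^{m-1}$, and with the mean of $\nu$ over $K_1\times\dots\times K_{m-1}$
as the weight. This gives
\[
\sum_{K\in\T}|K|(\omega_K^d)^s\psi_{-1}(\av{\nu}{K})\lesssim\int\omega^s\psi_{d-1}(\nu)
\lesssim\tau^{s-1}L(1/\tau)\int\omega L(\omega).
\]
The resulting series in $\tau$ converges, and (\ref{Sd}) finishes the proof.
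\end{proof}

\begin{proof}[Proof of Proposition \ref{single} for $p>2$]
Suppose first that $|F|\leq\sigma\mathbf{1}_E$ and $|G|\leq\omega\mathbf{1}_{E'}$, and put
\[
X=\int_E\sigma L(\sigma),\qquad Y=\int_{E'}\omega L(\omega).
\]
We claim that
\begin{equation}
\Lambda_\X(F,G)\lesssim2^{\delta k}X^{1/r}Y^{1/r'}\qquad\text{for }r=2\text{ and }r=q.\label{restr}
\end{equation}
The case $r=2$ is contained in (\ref{two}). For $r=q$, let
$\omega'=\omega\mathbf{1}_{E'}$ and note that $(\sigma,\omega')$ still satisfies
(\ref{H}). For $t=1,\frac12,\frac14,\dots$ let $\X_t$ consist of those $K\in\X$ with
$t/2<\av{\omega'}{K}\leq t$. The remaining rectangles contribute nothing. The weights
$\mu=1+\sigma$ and $\nu=1+\omega'/t$ are adapted to $\X_t$, and Propositions
\ref{iterate} and \ref{other} give
\[
\Q'_{\X_t}(G,\nu)\lesssim k\,tL(1/t)\,Y,\qquad
\Q_{\X_t}(F,\mu)\lesssim k^{2d}2^{3\varepsilon Nk}\min\{X,t^{-s}Y\}.
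\]
Lemma \ref{separate} now shows that
\[
\Lambda_{\X_t}(F,G)\lesssim2^{\delta k}\left(tL(1/t)Y\right)^{\frac12}X^{\frac1q}
\left(t^{-s}Y\right)^{\frac12-\frac1q}.
\]
This can be summed in $t$ by (\ref{par1}), which proves (\ref{restr}).

We finish with Marcinkiewicz's argument. Normalize $f$ and $g$ to have norm one. For
$l,m\in\mathbb{Z}$ let $E_l=\{2^{l-1}<|f|\leq2^l\}$ and $E'_m=\{2^{m-1}<|g|\leq2^m\}$,
and put
\[
x_l=2^{lp}\int_{E_l}\sigma L(\sigma),\qquad y_m=2^{mp'}\int_{E_m'}\omega L(\omega),
\]
so that $\sum x_l+\sum y_m\lesssim1$. Since $\Lambda_\X$ is subadditive in each
argument and $2<p<q$, inequality (\ref{restr}) gives, for some $c>0$,
\begin{align*}
2^{-\delta k}\Lambda_\X(f\sigma,g\omega)
&\lesssim\sum_{l,m}\min_{r\in\{2,q\}}2^{(lp-mp')(\frac1p-\frac1r)}x_l^{1/r}y_m^{1/r'}\\
&\leq\sum_{l,m}2^{-c|lp-mp'|}(x_l+y_m)\lesssim1.
\end{align*}
Proposition \ref{single}, and with it Theorem \ref{model}, is now proved.
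\end{proof}

\subsection{Product singular integrals}

By a \emph{Journ\'e operator} we mean a $d$-parameter singular integral operator $T$
in the sense of \cite{Jo} that is bounded on $L^2$ together with its partial
adjoints. We use only the representation theorem of Martikainen \cite{Ma} for $d=2$
and of Ou \cite{Ou} for $d\geq3$. See \cite{Gr} and \cite{Ou} for the agreement of
their classes with Journ\'e's, and \cite{HPW} for a list of the dyadic operators when
$d=2$. The theorem states that there are $C_T,\delta_T>0$ such that
\begin{equation}
\ip{TF}{G}=\mathbf{E}_{\mathcal{R}}\sum_{i,j\in\mathbb{Z}_+^d}a_{i,j}\ip{S^{i,j}_{\mathcal{R}}F}{G},
\qquad|a_{i,j}|\leq C_T2^{-\delta_Tk(i,j)}.\label{rep}
\end{equation}
Here $\mathbf{E}_{\mathcal{R}}$ is an expectation over products of dyadic grids, and
$k(i,j)$ is one more than the largest entry of $i$ and $j$. When $d=2$, each
$S^{i,j}_{\mathcal{R}}$ is a sum of boundedly many shifts, partial paraproducts and
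full paraproducts, so that $|\ip{S^{i,j}_{\mathcal{R}}F}{G}|$ is dominated by
boundedly many model forms of complexity $k(i,j)$. The operator $T$ is
\emph{paraproduct free} if only cancellative shifts occur, and then the same
domination holds for every $d$. This class includes all tensor products of Hilbert and
Riesz transforms. Since the operators $S^{i,j}_{\mathcal{R}}$ are uniformly bounded
on $L^2$, the identity (\ref{rep}) extends from test functions to all $F,G\in L^2$.

\begin{theorem}
\label{main}Suppose that $1<p<\infty$, and let $A,B$ be Young functions.
\begin{enumerate}
\item Let $T$ be a Journ\'e operator, assumed paraproduct free if $d\geq3$. If
$\bar A\in B^\ast_{p'}$ and $\bar B\in B_p^\ast$, then for all $u,w\geq0$ satisfying
(\ref{bump}),
\[
\Vert w\,T(fu)\Vert_{L^p}\leq C_{T,p,A,B}\,\mathbb{A}(u,w)\,\Vert f\Vert_{L^p},\qquad fu\in L^2.
\]
\item Conversely, if (\ref{bump}) implies (\ref{norm}) for the multiple Hilbert
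transform on $\mathbb{R}^d$, then $\bar A\in B^\ast_{p'}$ and $\bar B\in B_p^\ast$.
\end{enumerate}
\end{theorem}

\begin{proof}
Insert Theorem \ref{model} with $\delta=\delta_T/2$ into (\ref{rep}). At most $k^{2d}$
pairs $(i,j)$ have $k(i,j)=k$, and so
\[
|\ip{T(fu)}{gw}|\lesssim\mathbb{A}(u,w)\Vert f\Vert_{L^p}\Vert g\Vert_{L^{p'}}
\]
whenever $g$ and $gw$ are bounded with bounded support. Part (1) follows by duality.
Part (2) is proved in Example \ref{sharp} of the appendix.
\end{proof}

Power bumps $A(t)=t^{p\theta}$ and $B(t)=t^{p'\theta}$ are admissible for every
$\theta>1$. The criterion (\ref{inverse}) in the appendix gives the exact threshold
for logarithmic bumps.

\begin{corollary}
\label{logs}Let $A(t)=t^p\log^\alpha(e+t)$ and $B(t)=t^{p'}\log^\beta(e+t)$ with
$\alpha,\beta\geq0$. If
\[
\alpha>d(p-1)\qquad\text{and}\qquad\beta>d(p'-1),
\]
then (\ref{bump}) implies (\ref{norm}) for every $T$ in Theorem \ref{main}(1). For the
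multiple Hilbert transform both inequalities are necessary for this implication.
\end{corollary}

We also obtain a product version of an inequality of P\'erez \cite{Pe}.

\begin{corollary}
Let $1<p<\infty$ and $\Phi(t)=t\log^\alpha(e+t)$ with $\alpha>d(p-1)$, and put
$\mathcal{M}_\Phi\omega(x)\equiv\sup_{R\ni x}\Vert\omega\Vert_{\Phi,R}$. Then for $T$
as above and every weight $\omega$,
\[
\int|TF|^p\,\omega\leq C\int|F|^p\,\mathcal{M}_\Phi\omega,\qquad F\in L^2.
\]
\end{corollary}

\begin{proof}
We may assume that $\mathcal{M}_\Phi\omega$ is not identically $0$ or $\infty$. Take
$w=\omega^{1/p}$, $u=(\mathcal{M}_\Phi\omega)^{-1/p}$, $A(t)=\Phi(t^p)$ and
$B(t)=t^{2p'}$. Then $u\,\Vert w\Vert_{A,R}\leq1$ on each rectangle $R$, so
$\mathbb{A}(u,w)\leq1$.
\end{proof}

\subsection{Concluding remarks}

We have not settled the case of Journ\'e operators with paraproduct terms in three or
more parameters. In a sum of type (II) the Carleson sequence depends on the cubes in
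the other variable, which forces us to treat the Carleson variable first. When
$d\geq3$, a product Carleson condition in several variables can occur together with
a shift in the rest, and Lemmas \ref{transfer} and \ref{separate} do not cover that
situation.

\section{Appendix}

We begin by restating the condition $\bar B\in B_p^\ast$ in terms of $B$. We have
$t\leq B^{-1}(t)\bar B^{-1}(t)\leq2t$, and by Fubini's theorem,
\[
\int_1^\infty\frac{L(t)}{\bar B^{-1}(t)^p}\,dt
=p\int_{\bar B^{-1}(1)}^\infty\Big(\int_1^{\bar B(y)}L(t)dt\Big)\frac{dy}{y^{p+1}}.
\]
Since $\int_1^xL\approx xL(x)$ for $x\geq2$, it follows that (\ref{Bp}) is equivalent to
\begin{equation}
\int_1^\infty\Big(\frac{B^{-1}(t)}{t}\Big)^pL(t)\,dt<\infty.\label{inverse}
\end{equation}

\begin{lemma}
\label{regular}Suppose that $\bar B\in B_p^\ast$ and $0<\zeta<p'-1$. Then there is an
increasing bijection $B_\ast$ of $[0,\infty)$ such that
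\begin{enumerate}
\item $\av{B_\ast(|f|)}{R}\leq1$ whenever $\Vert f\Vert_{B,R}\leq1$,
\item $\lambda^{p'-\zeta}B_\ast(y)\leq B_\ast(\lambda y)\leq\lambda^{p'+\zeta}B_\ast(y)$
for $\lambda\geq1$ and $y\geq0$,
\item $\displaystyle\sup_{y>0}\sum_{\lambda\in2^{\mathbb{Z}}}(\lambda y)^p\,
B_\ast(\lambda y)^{1-p}\,L(B_\ast(\lambda y))<\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\beta(t)=t^{-1/p'}B^{-1}(t)$. Since $B^{-1}$ is increasing and concave, $\beta$
varies by a bounded factor on each interval $[2^i,2^{i+1}]$. So (\ref{inverse}) says
that $\sum_{i\geq0}\beta(2^i)^pL(2^i)<\infty$. For a small $\kappa>0$ define
\[
\beta_\ast(t)\equiv\sup_{\tau\geq1}\beta(\tau)\min\{t/\tau,\tau/t\}^\kappa,\qquad
\varphi(t)\equiv t^{1/p'}\beta_\ast(t),\qquad B_\ast\equiv\tfrac12\varphi^{-1}.
\]
For $\lambda\geq1$ we have
$\lambda^{-\kappa}\leq\beta_\ast(\lambda t)/\beta_\ast(t)\leq\lambda^\kappa$. Thus
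$\varphi$ is an increasing bijection and (2) holds, provided $\kappa$ is small. As
$\varphi\geq B^{-1}$ on $[1,\infty)$, we have $B_\ast\leq\frac12(1+B)$, and this gives
(1). Next,
\[
\sum_{j\in\mathbb{Z}}\beta_\ast(2^j)^pL(2^j)\lesssim\sum_{i\geq0}\beta(2^i)^pL(2^i)
\sum_{j\in\mathbb{Z}}2^{-\kappa p|i-j|}(1+|i-j|)^{d-1}<\infty.
\]
With $t_\lambda=\varphi^{-1}(\lambda y)$, the general term in (3) is comparable to
$\beta_\ast(t_\lambda)^pL(t_\lambda)$. Since $t_{2\lambda}\geq2t_\lambda$ by (2), we
obtain (3).
\end{proof}

\begin{example}
\label{sharp}Let $H$ be the multiple Hilbert transform on $\mathbb{R}^d$. As in the
usual test for maximal operators (compare \cite{LiLu}), take
\[
u=\mathbf{1}_{[0,1]^d},\qquad w(x)=B^{-1}(x_1\cdots x_d)\,\mathbf{1}_{[2,\infty)^d}(x).
\]
If a rectangle $R$ meets $[0,1]^d$ and contains a point $x\in[2,\infty)^d$, then
$|R|\geq2^{-d}x_1\cdots x_d$. By the concavity of $B^{-1}$,
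\[
\Vert u\Vert_{B,R}\leq\frac1{B^{-1}(|R|)}\leq\frac{2^d}{w(x)}.
\]
Thus (\ref{bump}) holds for every $A$. On the other hand,
$Hu(x)\geq\pi^{-d}(x_1\cdots x_d)^{-1}$ on $[2,\infty)^d$, so (\ref{norm}) with $f=u$
forces
\[
\int_{2^d}^\infty\Big(\frac{B^{-1}(t)}t\Big)^p\,\frac{\log^{d-1}(2^{-d}t)}{(d-1)!}\,dt<\infty.
\]
This is (\ref{inverse}), and hence $\bar B\in B_p^\ast$. Since $H^\ast=\pm H$, the
dual example shows that $\bar A\in B_{p'}^\ast$.
\end{example}

\end{document}
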